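\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The waist of the ball from Brouwer's fixed point theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Akopyan and Karasev proved that every continuous map from the unit ball $B^n$ to $\R^k$ has a fiber whose lower Minkowski content is at least the volume of $B^{n-k}$. They deduced this from Gromov's waist theorem for the sphere, whose proof needs an equivariant extension of the Borsuk--Ulam theorem and an analysis of thin convex partitions. We give a short proof from scratch, using calculus and Brouwer's fixed point theorem. The same proof allows any $k$-dimensional metrizable space as the target.
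\end{abstract}

\maketitle

\section{Introduction}

Let $B^j\subset\R^j$ be the closed unit ball and $v_j$ its volume, with $v_0=1$. Write $X+t$ for the set of points at distance at most $t$ from $X$. On the unit sphere $S^d$, distance is geodesic and $\sigma$ is surface measure. Our goal is the following theorem.

\begin{theorem}[Akopyan--Karasev \cite{AK}]\label{ball}
Let $1\le k\le n$ and let $f\colon B^n\to\R^k$ be continuous. Then for some $y\in\R^k$,
\[
\liminf_{t\to0^+}\frac{\vol_n\bigl(f^{-1}(y)+t\bigr)}{v_kt^k}\ \ge\ v_{n-k}.
\]
\end{theorem}

Orthogonal projections show that the bound is sharp. In \cite{AK}, following a transport idea of Klartag \cite{K1}, Archimedes' projection $S^{n+1}\to B^n$ reduces Theorem~\ref{ball} in a few lines to the next statement, which contains all the difficulty.

\begin{theorem}[Gromov \cite{G}, Memarian \cite{M}]\label{sphere}
Let $1\le k<d$ and let $F\colon S^d\to\R^k$ be continuous. Then there is $y\in\R^k$ such that
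\[
\sigma\bigl(F^{-1}(y)+t\bigr)\ \ge\ \sigma\bigl(S^{d-k}+t\bigr)\qquad\text{for all } 0<t<\pi/2 .
\]
\end{theorem}

Gromov's theorem also covers $k=d$, where it is the Borsuk--Ulam theorem. We do not prove that case, and Theorem~\ref{ball} does not need it, even for $k=n$.

\subsection*{Known proofs}
To my knowledge, all previous proofs for arbitrary continuous maps follow Gromov's scheme, which has three parts:
\begin{enumerate}
\item a Borsuk--Ulam theorem for the automorphism group of a binary tree, giving convex partitions whose ``centers'' lie in one fiber;
\item a choice of cuts that makes every cell nearly $k$-dimensional (a ``pancake'');
\item concavity estimates of Brunn--Minkowski type on the limiting pancakes, together with a suitable continuous choice of centers.
\end{enumerate}
Memarian \cite{M} gave the complete proof for the sphere, and Karasev and Volovikov \cite{KV} extended it to manifold targets. For the Gaussian analogue, Klartag \cite{K1} replaced the characteristic classes in (1) by a parity argument, and Akopyan and Karasev \cite{AK2} shortened (3) by using Caffarelli's contraction theorem. Both keep the three-part scheme. Almgren's min-max theory gives sharp volume bounds by another deep route, under regularity assumptions on the map; see \cite{Gu}.

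\subsection*{What is new}
We prove Theorem~\ref{sphere} without any of (1)--(3). If all fibers of $F$ were small, we could choose a point $g(y)\notin F^{-1}(y)$ continuously in $y$. Then $F\circ g$ would have no fixed point, contrary to Brouwer's theorem. To find $g$, we attach to each small set an explicit function satisfying a heat inequality (Section~\ref{s:barrier}). We then move a constant map in small steps guided by these functions (Section~\ref{s:descent}). The sharp constant comes from checking the sign of one integrand.

Brouwer's theorem is the only input beyond basic analysis and linear algebra. In particular, no theory of partial differential equations is used. The passage from the sphere to the ball is that of \cite{AK}, and we include it in full. Section~\ref{s:targets}, which is not needed for Theorem~\ref{ball}, extends both theorems to all $k$-dimensional metrizable targets. That extension appears to be new already for polyhedra; compare \cite[Section~2]{AHK}.

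\subsection*{Sources of ideas}
No result from the following works is used, but their ideas are. Inequality \eqref{super} is a barrier condition for mean curvature flow in higher codimension, in the spirit of \cite{AS,ST}. Our barrier was suggested by Huisken's monotonicity formula \cite{H} and Klartag's stochastic treatment of tubes \cite{K2}. The system \eqref{ode} is the classical duality between the Wright--Fisher diffusion and a death process \cite{T}. Steps of length $h$ that take time of order $h^2$ come from the Kohn--Serfaty game \cite{KS}. Lemma~\ref{select} is a form of the principle that a $k$-parameter family can avoid critical points of index greater than $k$; see \cite{LS}.

\section{A barrier for a small set}\label{s:barrier}

Fix $1\le k<d$, and put $S=S^d$ and $m=d-k\ge1$. A great $m$-sphere is a set $\Sigma=S\cap V$, where $V\subset\R^{d+1}$ is a linear subspace of dimension $m+1$. Let $z_V$ be the orthogonal projection of $z$ onto $V$. For $0<t<\pi/2$,
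\[
\Sigma+t=\{z\in S:\ |z_V|\ge\cos t\}.
\]
The measure $\tau(t)$ of this tube does not depend on $\Sigma$.

Call a smooth function $u(x,s)$ on $S\times[0,\infty)$ a \emph{barrier} if, for every great $m$-sphere $\Sigma$,
\begin{equation}\label{super}
\partial_su\ \ge\ \Delta_\Sigma u\qquad\text{on }\Sigma\times[0,\infty).
\end{equation}
Here $\Delta_\Sigma u$ is the Laplacian of the restriction to $\Sigma$. Equivalently, it is the trace over $T_x\Sigma$ of the spherical Hessian $\nabla^2u$. Nonnegative linear combinations of barriers are barriers.

\begin{lemma}\label{barrier}
Let $Z\subset S$ be compact, possibly empty, and suppose that $\sigma(Z+t)<\tau(t)$ for some $0<t<\pi/2$. Then there is a barrier $u$ such that $u(\cdot,0)>0$ on $Z$, and $u(\cdot,s)<0$ on all of $S$ for all large $s$.
\end{lemma}

\begin{proof}
Choose $r\in(t,\pi/2)$ with $\sigma(Z+r)<\tau(t)$. Choose a smooth $\chi\colon S\to[0,1]$ with $\chi=1$ on $Z+r$ and $\int\chi\,d\sigma<\tau(t)$.

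\smallskip\noindent\emph{The kernel.}
Put $c=\cos t$. For a real variable $a$, put $b=a+c$ and $L=(c^2-a^2)\partial_a^2-ma\,\partial_a$. Since $c^2-a^2=b(2c-b)$,
\[
Lb^j=-\alpha_jb^j+\beta_jb^{j-1},\qquad \alpha_j=j(j+m-1),\quad \beta_j=cj(2j+m-2).
\]
The numbers $\alpha_j,\beta_j$ vanish for $j=0$ and are positive for $j\ge1$. For an integer $N\ge2$ to be chosen below, let $p_N(s)=e^{-\alpha_Ns}$ and solve successively
\begin{equation}\label{ode}
p_j'=-\alpha_jp_j+\beta_{j+1}p_{j+1},\qquad p_j(0)=0\qquad(j=N-1,\dots,0).
\end{equation}
Explicitly, $p_j(s)=\beta_{j+1}\int_0^se^{-\alpha_j(s-s')}p_{j+1}(s')\,ds'$. Thus all $p_j$ are positive for $s>0$. As $s\to\infty$, the functions $p_1,\dots,p_N$ decay exponentially and $p_0$ increases to a finite limit $p_0(\infty)>0$. With $b_+=\max(b,0)$, set
\[
K(a,s)=p_0(s)+p_1(s)\,b+\sum_{j=2}^Np_j(s)\,b_+^{\,j}.
\]
For $b>0$, the equations for the $p_j$ say exactly that $\partial_sK=LK$. For $b<0$ only the first two terms of $K$ remain, and \eqref{ode} gives $\partial_sK-LK=\beta_2p_2b$. Hence, for $b\neq0$,
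\begin{equation}\label{kernel}
\partial_sK-LK=\beta_2p_2\min(b,0),\qquad \partial_a^2K\ge0 .
\end{equation}

\smallskip\noindent\emph{The barrier.}
Given $x\in S$, take any great $m$-sphere $\Sigma$ through $x$ and define
\begin{equation}\label{u}
u(x,s)=\int_S\bigl(\chi(z)-\mathbf 1_{\Sigma+t}(z)\bigr)\,K(\ip xz,s)\,d\sigma(z).
\end{equation}
By rotational symmetry, the contribution of $\mathbf 1_{\Sigma+t}$ depends only on $s$, so $u$ is well defined. It is also smooth. Indeed, locally $x=R_xx_0$ with $x_0$ fixed and $R_x$ a rotation depending smoothly on $x$, and the contribution of $\chi$ equals $\int\chi(R_xz)K(\ip{x_0}z,s)\,d\sigma(z)$.

To check \eqref{super}, fix $\Sigma=S\cap V$ and use it in \eqref{u} for all $x\in\Sigma$. We may differentiate twice in $x$ under the integral, by dominated convergence: $\partial_aK$ is Lipschitz in $a\in[-1,1]$ and smooth away from $a=-c$, and $\{z:\ip xz=-c\}$ is a null set. The function $a=\ip xz$ of $x\in\Sigma$ satisfies $\Delta_\Sigma a=-ma$ and $|\nabla_\Sigma a|^2=|z_V|^2-a^2$. So the chain rule and \eqref{kernel} give
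\begin{equation}\label{sign}
(\partial_s-\Delta_\Sigma)\,K(\ip xz,s)=\beta_2p_2\min(b,0)+\bigl(c^2-|z_V|^2\bigr)\,\partial_a^2K .
\end{equation}
If $z\in\Sigma+t$, then $|z_V|\ge c$, so both \eqref{sign} and $\chi-\mathbf 1_{\Sigma+t}$ are $\le0$. If $z\notin\Sigma+t$, then $|a|\le|z_V|<c$, so $b>0$ and both are $\ge0$. Their product is therefore nonnegative, and integrating it proves \eqref{super}.

\smallskip\noindent\emph{Time zero.}
Fix $r'\in(t,r)$ and let $x\in Z$. We have $K(a,0)=(a+c)_+^N$. The function $\chi-\mathbf 1_{\Sigma+t}$ is nonnegative within distance $r$ of $x$. It equals $1$ at the points within distance $r'$ of $x$ that lie outside $\Sigma+t$. Since $r'>t$ and $m<d$, these points form a set of measure $\eta>0$, and $\eta$ does not depend on $x$. Therefore
\[
u(x,0)\ \ge\ \eta\,(\cos r'+c)^N-\sigma(S)\,(\cos r+c)^N .
\]
Choose $N$ so large that the right side is positive.

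\smallskip\noindent\emph{Large time.}
As $s\to\infty$, $u(x,s)$ tends uniformly in $x$ to $p_0(\infty)\bigl(\int\chi\,d\sigma-\tau(t)\bigr)<0$.
\end{proof}

\section{Following barriers back in time}\label{s:descent}

Let $Q$ be a compact polyhedron of dimension at most $k$ in a Euclidean space. For Theorems \ref{ball} and \ref{sphere} it will be a cube in $\R^k$. We use only that $Q$ is compact and has $\delta$-nets of size $O(\delta^{-k})$ as $\delta\to0$.

\begin{lemma}\label{select}
Let a vector $G(y)\in\R^{d+1}$ and a symmetric operator $M(y)$ on $\R^{d+1}$ be Lipschitz functions of $y\in Q$. Suppose that each $M(y)$ has at least $k+1$ positive eigenvalues, counted with multiplicity. Then for every $\varepsilon>0$ there is a Lipschitz field of unit vectors $e(y)$, lying in the sum of the positive eigenspaces of $M(y)$, with $\ip{G(y)}{e(y)}\le\varepsilon$ for all $y$.
\end{lemma}

\begin{proof}
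Let $A(y)$ be $M(y)$ with its negative eigenvalues replaced by $0$. This is the nearest point to $M(y)$, in the Hilbert--Schmidt norm, in the convex cone of positive semidefinite operators. Hence $A$ is Lipschitz. By compactness, the $k+1$ largest eigenvalues of $A(y)$ are bounded below by some $\lambda>0$.

Call a vector $\xi$ with $|\xi|\le\varepsilon$ \emph{bad} if $A(y)(\xi-G(y))=0$ for some $y\in Q$. Take a $\delta$-net in $Q$ of size $O(\delta^{-k})$. A bad $\xi$ satisfies $|A(y_0)(\xi-G(y_0))|\le C_0\delta$ for some net point $y_0$, with $C_0$ independent of $\delta$ and $\xi$. For each $y_0$, this confines $k+1$ orthogonal coordinates of $\xi$ to intervals of length $2C_0\delta/\lambda$. So the bad vectors lie in a set of volume $O(\delta^{-k}\delta^{k+1})=O(\delta)$. Letting $\delta\to0$, we see that some $\xi$ with $|\xi|\le\varepsilon$ is not bad. Put
\[
e=\frac{A(\xi-G)}{|A(\xi-G)|}.
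\]
This field is Lipschitz and lies in the range of $A$. Since $A$ is positive semidefinite, $\ip{\xi-G}{e}\ge0$. Thus $\ip Ge\le\ip\xi e\le\varepsilon$.
\end{proof}

\begin{lemma}\label{descent}
Let $U_y=\sum_{i=1}^\ell\psi_i(y)u_i$, where the $u_i$ are barriers and the $\psi_i\colon Q\to[0,\infty)$ are Lipschitz. Suppose that for some $s_0>0$ we have $U_y(x,s_0)<0$ for all $x\in S$ and $y\in Q$. Then there is a continuous map $g\colon Q\to S$, homotopic to a constant, with $U_y(g(y),0)<0$ for all $y\in Q$.
\end{lemma}

\begin{proof}
On $T_xS=x^\perp$ consider the symmetric operator
\[
H=\nabla^2U_y(x,s)-\tfrac1m\,\partial_sU_y(x,s)\,I .
\]
Every $m$-dimensional subspace of $T_xS$ is tangent to a great $m$-sphere, so by \eqref{super} the trace of $H$ over it is $\le0$. Hence $H$ has at most $m-1$ positive eigenvalues, and so at least $d-m+1=k+1$ nonpositive ones.

Let $e\perp x$ be a unit vector, let $0<h\le1$, and let $h^2/(2m)\le s\le s_0$. Taylor's formula gives
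\begin{equation}\label{taylor}
U_y\Bigl(x\cos h+e\sin h,\ s-\frac{h^2}{2m}\Bigr)\le U_y(x,s)+h\ip{\nabla U_y(x,s)}{e}+\frac{h^2}2\ip{He}{e}+Ch^3 .
\end{equation}
The constant $C$ depends only on $m$ and on bounds for the $\psi_i$ and for the derivatives of the $u_i$ on $S\times[0,s_0]$.

Fix such $h$ and $s$, and let $g\colon Q\to S$ be Lipschitz. With $x=g(y)$, put $G(y)=\nabla U_y(x,s)$, and let $M(y)$ equal $hI-H$ on $x^\perp$ and $0$ on $\R x$. Lemma~\ref{select} with $\varepsilon=h^2$ gives a Lipschitz unit field $e(y)\perp g(y)$ with $\ip{He}e\le h$ and $\ip Ge\le h^2$. The map $\tilde g=g\cos h+e\sin h$ from $Q$ to $S$ is Lipschitz and homotopic to $g$. By \eqref{taylor},
\[
U_y\Bigl(\tilde g(y),\ s-\frac{h^2}{2m}\Bigr)\le U_y(g(y),s)+(C+2)h^3\qquad\text{for all }y\in Q .
\]
Note that the error term does not involve the Lipschitz constant of $g$.

Start at time $s_0$ with a constant map, and take $J$ such steps with $h=\sqrt{2ms_0/J}$. We arrive at time $0$ with a map $g$ satisfying
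\[
U_y(g(y),0)\ \le\ \max_{x\in S,\ y'\in Q}U_{y'}(x,s_0)+2ms_0(C+2)h .
\]
The maximum is negative, so the right side is negative for large $J$.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{sphere}]
Let $Q\subset\R^k$ be a closed cube containing $F(S)$, and suppose that the theorem fails. Then Lemma~\ref{barrier} applies to every fiber $F^{-1}(y)$, with $t$ depending on $y$. If $u$ is the resulting barrier, then $y$ lies outside the compact set $F(\{x:u(x,0)\le0\})$. So $u(\cdot,0)>0$ on $F^{-1}(O)$ for some open neighborhood $O$ of $y$.

By compactness there are open sets $O_1,\dots,O_\ell$ covering $Q$, barriers $u_1,\dots,u_\ell$, and $s_0>0$ such that
\begin{equation}\label{cover}
u_i(\cdot,0)>0\ \text{ on }F^{-1}(O_i),\qquad u_i(\cdot,s_0)<0\ \text{ on }S .
\end{equation}
Take a Lipschitz partition of unity $(\psi_i)$ on $Q$ subordinate to $(O_i)$, and put $U_y=\sum_i\psi_i(y)u_i$. By \eqref{cover}, $U_y(x,0)>0$ whenever $F(x)=y$, and Lemma~\ref{descent} gives a continuous $g\colon Q\to S$ with $U_y(g(y),0)<0$ for all $y$. Hence $F(g(y))\ne y$ for all $y\in Q$. This contradicts Brouwer's theorem for $F\circ g\colon Q\to Q$.
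\end{proof}

\begin{proof}[Proof of Theorem~\ref{ball}, following \cite{AK}]
Write a point of $S^d$ as $(w,\rho\theta)$, with $w\in B^j$, $\theta\in S^{d-j}$ and $\rho=\sqrt{1-|w|^2}$. Then
\begin{equation}\label{area}
d\sigma=\sqrt{1+|\nabla\rho|^2}\;\rho^{d-j}\,dw\,d\theta=\rho^{d-j-1}\,dw\,d\theta .
\end{equation}
The case $d=j+1$ is Archimedes' theorem: the projection $S^{j+1}\to B^j$ sends $\sigma$ to $2\pi$ times Lebesgue measure. In particular, $S^{j+1}$ has total measure $2\pi v_j$.

Now let $d=n+1$. In the coordinates \eqref{area} with $j=k$, the tube around the great sphere $\{w=0\}$ is $\{|w|\le\sin t\}$, and $\theta$ ranges over $S^{n-k+1}$. Hence
\[
\tau(t)=2\pi v_{n-k}\,v_kt^k\,(1+o(1))\qquad(t\to0^+).
\]
Let $P\colon S^{n+1}\to B^n$ be the projection, and let $y$ be given by Theorem~\ref{sphere} for $F=f\circ P$. Since $P$ is $1$-Lipschitz, it maps $F^{-1}(y)+t$ into $f^{-1}(y)+t$. Therefore
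\[
2\pi\vol_n\bigl(f^{-1}(y)+t\bigr)\ \ge\ \sigma\bigl(F^{-1}(y)+t\bigr)\ \ge\ \tau(t)\qquad(0<t<\pi/2).
\]
Divide by $2\pi v_kt^k$ and let $t\to0^+$.
\end{proof}

\section{A by-product: arbitrary targets}\label{s:targets}

A space has covering dimension at most $k$ if every finite open cover has a finite open refinement in which each point lies in at most $k+1$ sets. This property passes to closed subsets.

\begin{theorem}
Theorems \ref{ball} and \ref{sphere} remain true with $\R^k$ replaced by any metrizable space $Y$ of covering dimension at most $k$, for example a $k$-dimensional polyhedron.
\end{theorem}

\begin{proof}
The passage to the ball does not involve the target, so it suffices to treat $F\colon S\to Y$. We may assume that $Y=F(S)$, which is compact. If the conclusion fails, we obtain as before a finite open cover of $Y$ and barriers satisfying \eqref{cover}. Refine the cover, repeating barriers as necessary, so that each point lies in at most $k+1$ of the sets $O_1,\dots,O_\ell$. A subordinate continuous partition of unity is then a map $\psi$ from $Y$ to the $k$-skeleton $Q$ of the standard simplex in $\R^\ell$.

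For $q\in Q$ put $U_q=\sum_iq_iu_i$. Lemma~\ref{descent} gives a null-homotopic $g\colon Q\to S$ with $U_q(g(q),0)<0$ for all $q$. The map $g\circ\psi\circ F\colon S\to S$ is null-homotopic, so it extends to a map $B^{d+1}\to S$. By Brouwer's theorem the extension has a fixed point $x$, which necessarily lies in $S$. For $q=\psi(F(x))$ we have $g(q)=x$, so $U_q(x,0)<0$. But \eqref{cover} gives $U_q(x,0)>0$, a contradiction.
\end{proof}

\end{document}
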